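# Infinitely many families of periodic orbits of planar three-body problem with unequal mass and zero angular momentum

Claude

*Autonomous unpublished manuscript*

**Abstract** *We prove that the Newtonian planar three-body problem with masses $(1,1,m)$ has infinitely many families of collisionless periodic orbits with zero angular momentum and isosceles collinear initial conditions, for every $m$ with $4\le m<55/4$. Each free group word $ab^jaba^jb$ with $j\ne-2$ is realized by infinitely many such orbits. The number of families grows at least exponentially with the word length. Along these explicit words the scale-invariant average period tends to $\pi m^{3/2}/\sqrt{2(m+1)}$, so the empirical law $3.074m-0.617$ is not universal. The proofs use no numerical integration.*

Most known periodic three-body orbits with zero angular momentum were found by computer. In 2013, Šuvakov and Dmitrašinović [1] found 13 orbits with equal mass. In 2017, Li and Liao [2] added over six hundred families, and Li, Jing and Liao [3] found 1349 families with masses $(1,1,m)$ at seven values of $m$. In 2021, Li, Li and Liao [4] computed many more orbits with unequal mass and nonzero angular momentum. In 2024, Hristov and Hristova [5] saw signs of a sequence of equal-mass orbits approaching zero energy. In 2026, Šuvakov [6] catalogued over 1.5 million equal-mass orbits. All these lists are finite and numerical.

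On the rigorous side, Moeckel and Montgomery [7], building on [8], realized every family up to rotation. They needed nearly equal masses and small *nonzero* angular momentum. Chen [9] obtained infinitely many planar isosceles periodic orbits, but these have collisions. In this paper, we prove that the setting of [3] contains infinitely many collisionless families for a whole interval of masses.

Let $G=m_1=m_2=1$ and $m_3=m$, so that $\ddot{\mathbf r}_i=\sum_{j\ne i}m_j(\mathbf r_j-\mathbf r_i)/r_{ij}^3$. The isosceles collinear initial conditions are
$$\mathbf r_1=-\mathbf r_2=(-1,0),\quad \mathbf r_3=0,\quad \dot{\mathbf r}_1=\dot{\mathbf r}_2=(v_1,v_2),\quad \dot{\mathbf r}_3=-\tfrac2m(v_1,v_2).\tag{1}$$
Their angular momentum vanishes. Solutions may be rescaled freely, and $T^*=T|E|^{3/2}$ is invariant under rescaling, where $T$ is the period and $E$ the energy.

Firstly, we show that the zero-energy solution with $v_1=0$ tends to Euler's collinear shape after one binary collision. This is a case of the isosceles analysis of Devaney [10] and Simó [11], in McGehee's coordinates [12]; we prove it with explicit barriers. Secondly, we show that nearby solutions miss this collision and then follow a collinear solution in which one body makes a long excursion. Thirdly, we use the spiralling at Euler's shape, an idea taken from [8], to reach a mirror configuration. A Riccati estimate excludes all remaining collisions. The sign argument for the torque on a pair is related to one used for equal-mass free fall in [13].

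Families are identified by Montgomery's method [14]. A collinear instant, or syzygy, has type $i$ if body $i$ is in the middle. Write $a$ for each syzygy of type 1 and $b$ for each of type 2, with exponent $+1$ or $-1$ according to the direction in which the equator of the shape sphere is crossed [6]. A family is a cyclic reduced word, up to reflection, time reversal and exchange of bodies 1 and 2. Its length is $L_f$. Below, "periodic" means periodic in the inertial frame.

**Theorem 1.** *Let $4\le m<55/4$. For every integer $j\neq-2$, there are infinitely many collisionless periodic orbits with initial conditions (1) and word*
$$ab^j\,ab\,a^jb,\qquad L_f=2|j|+4.$$
*Different $j$ give different families.*

**Theorem 2.** *Let $4\le m<55/4$. For all large $L$, the collisionless periodic orbits with initial conditions (1) form at least $2^{L/21}$ families with $L_f\le L$.*

These orbits start near $v_1=0$, $v_2^2=m(4m+1)/(2m+4)$. This point lies outside the square $[0,1]^2$ searched in [3].

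The orbits of [3] fit the law $T^*/L_f=3.074m-0.617$. For equal masses, a dependence of this ratio on the sequence of orbits was seen numerically in [15]. For unequal masses we obtain an exact value.

**Theorem 3.** *One orbit can be chosen from each family of Theorem 1 so that*
$$\frac{T^*}{L_f}\longrightarrow T_K=\frac{\pi m^{3/2}}{\sqrt{2(m+1)}}\qquad(|j|\to\infty).$$

TABLE I. Comparison with [3] at the four masses of that paper covered here.

| $m$ | Families in [3] | Families here | $3.074m-0.617$ | $T_K$ |
|---|---|---|---|---|
| 4 | 85 | infinitely many | 11.68 | 7.95 |
| 5 | 35 | infinitely many | 14.75 | 10.14 |
| 8 | 17 | infinitely many | 23.98 | 16.76 |
| 10 | 9 | infinitely many | 30.12 | 21.18 |

In summary, for every $m\in[4,55/4)$ the initial conditions (1) contain infinitely many families, their number grows exponentially, and the linear period law fails along an explicit sequence. The argument does not cover $m=0.5$, $0.75$ and $2$, also studied in [3]. Nor does it cover $m\ge55/4$, where the spiralling stops.

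---

# Supplementary information: proofs

Throughout, $4\le m<55/4$, the angular momentum is zero, and we work modulo rotations. Identify the plane with $\mathbb C$, and put $\kappa=(m+2)/m$ and
$$Y=\tfrac12(\mathbf r_2-\mathbf r_1),\quad Z=\mathbf r_3-\tfrac12(\mathbf r_1+\mathbf r_2),\quad r^2=|Y|^2+|Z|^2/\kappa,\quad Z/Y=\varphi+i\psi .$$
Then
$$E=|\dot Y|^2+\frac{|\dot Z|^2}{\kappa}-\frac1{2|Y|}-\frac m{|Z+Y|}-\frac m{|Z-Y|}.$$
Define $dt=r^{3/2}d\tau$ and $v=r_\tau/r$. The maps $\varphi\mapsto-\varphi$ and $\psi\mapsto-\psi$ are symmetries. They fix the isosceles and the collinear motions, respectively.

Binary collisions are regularized by Levi-Civita's method. Let $\mathbf q$ be the relative vector of the close pair, with $\ddot{\mathbf q}=-\mu_0\mathbf q/|\mathbf q|^3+O(1)$. In axes attached to the direction of the third body, write the position and inertial velocity as
$$\mathbf q=\zeta^2,\qquad \dot{\mathbf q}=2p/\bar\zeta,\qquad \zeta=\xi+i\eta,\qquad p=p_1+ip_2 .$$
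In the time $\int dt/|\mathbf q|$ the flow is analytic. The colliding solutions used below have $\eta=p_2=0$. To first order in $(\eta,p_2)$,
$$\mathbf q\times\dot{\mathbf q}=2(\xi p_2-\eta p_1),\qquad \arg\mathbf q+\frac{\mathbf q\times\dot{\mathbf q}}{\mu_0}\frac{d|\mathbf q|}{dt}=\frac{4p_1p_2-2\mathcal E\xi\eta}{\mu_0},\tag{S1}$$
where $\mathcal E=|\dot{\mathbf q}|^2/2-\mu_0/|\mathbf q|$. This linear change of $(\eta,p_2)$ has determinant $-4$, so both quantities in (S1) are regular at a collision. A variation with $\mathbf q\times\dot{\mathbf q}\neq0$ there removes the collision.

**The isosceles solution.** Put $Y=y$ and $Z=iz$, with $y=rc$, $z=\sqrt\kappa\,rs$, $c=\cos\theta$ and $s=\sin\theta$. Define
$$D=\frac{r_{13}}{r}=\sqrt{1+\frac{2s^2}{m}},\qquad S=\frac cD,\qquad u=\frac1D\Big(2m+\frac1{2S}\Big),\qquad w=\theta_\tau .$$
Then $\ddot y=-1/(4y^2)-my/r_{13}^3$, and at zero energy
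$$v^2+w^2=u,\qquad v_\tau=\frac{w^2}2,\qquad \frac{d}{dt}(r^2\dot\theta)=\frac{u_\theta}{2r},\qquad u_\theta=sc\Big(\frac1{2c^3}-\frac4{D^3}\Big).\tag{S2}$$
The minimum of $u$ is at the equilateral shapes $\pm\theta_L$, where $S=1/2$ and $\pi/4<\theta_L<\pi/3$. Its value is $u_L=(2m+1)/D_L$, with $D_L^2=(2m+4)/(2m+1)$. Put $V=v/\sqrt{u_L}$ and $W=u/u_L\ge1$. Per unit of angle travelled, $V$ increases at the rate $\frac12\sqrt{W-V^2}$.

Let $\gamma$ be the zero-energy isosceles solution with $r=1$, $\theta=v=0$ and $w>0$ at $t=0$.

**Lemma 1.** *For $t>0$, $\gamma$ has exactly one collision. Before it, $V<0.82$, and $V^2\le\frac{10}9\sin^2\frac\theta2$ where $S\ge\frac14$. After it, $\theta$ decreases to $\pi/4$. From then on $|\theta|<\theta_L$ and $V^2>0.85$, and $\gamma$ tends to the Euler rest point $\theta=0$, $v^2=2m+\frac12$.*

*Proof.* Since $D^{-2}=(m+2S^2)/(m+2)$ and $m\ge4$,
$$W=\Big(1+\frac{2S^2-\frac12}{m+\frac12}\Big)^{1/2}\Big(1+\frac{\frac1{4S}-\frac12}{m+\frac12}\Big)\le1+\frac29\cdot\frac{(1+S)(1-2S)^2}{4S}.\tag{S3}$$
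Here we used $\sqrt{1+x}\le1+x/2$ and the fact that the two increments have opposite signs. Also
$$S_\theta^2=\frac{(1-S^2)(m+2S^2)^2}{m(m+2)}\ge\frac58\qquad\text{for }S\le\tfrac12 .$$

On the way to the collision, use the barrier
$$\bar V=\frac{\sqrt{10}}3\sin\frac\theta2+\frac{2\sqrt5}{15}\Big(\frac12-\sqrt S\Big)_+^2 .$$
Put $\chi=(S^{-1/2}-2)_+$. By (S3), $W\le\frac{10}9+\chi(\chi+4)/18$. The second term of $\bar V$ has $\theta$-derivative at least $\chi/(6\sqrt2)$. Therefore
$$\bar V^2+4\bar V_\theta^2\ge\tfrac{10}9+\tfrac13\chi+\tfrac1{18}\chi^2\ge W .$$
Hence $V\le\bar V\le11\sqrt5/30<0.82$. In particular $w>0$ until the collision at $\theta=\pi/2$.

On the way back, put $q=\sqrt{2S}$ and $\bar\delta=\frac9{200}(4-5q+q^5)$. We claim that $4\bar\delta_\theta^2\ge W-1+2\bar\delta$ on $[\theta_L,\pi/2]$. After division by $(1-q^2)^2/q^2$, it suffices that
$$\tfrac{81}{640}(1+q^2)^2\ge\tfrac1{18}(2+q^2)+0.09\,q^2\,\Xi,\qquad \Xi=q+\frac2{1+q}+\frac2{(1+q)^2}.$$
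This follows from $0.0154+0.1975q^2+0.1265q^4\ge0.09q^2\Xi$. For $q\le\frac14$, use $\Xi\le4$. For $\frac14\le q\le1$, use $\Xi\le3.13$ and $0.0154+0.1265q^4\ge0.088q^2$.

Suppose that on the way back $V$ reaches or tends to $1$ at some $\theta_1\ge\theta_L$. Then $\delta=1-V$ vanishes at $\theta_1$ and satisfies $4\delta_\theta^2\le W-1+2\delta$. This gives $\delta=O((\theta-\theta_L)^2)$, so $A=\sup\delta/\bar\delta$ is finite. If $A>1$, then $\delta_\theta\le\sqrt A\,\bar\delta_\theta$, whence $A\le\sqrt A$, which is absurd. Thus $\delta\le\bar\delta=0.18$ at the collision, contradicting $V<0.82$.

So $\gamma$ passes $\theta_L$, and by (S2) it continues towards $\theta=0$. Since $W\ge1$, we have $V\ge\sin(\alpha/2)$ after a total angle $\alpha\le\pi$. Thus $V^2>0.85$ at $\theta=\pi/4$, and $V>1$ after $\theta=0$ is crossed. As $W\ge V^2$, the solution cannot return to $\pm\theta_L$. Since $v$ is increasing and bounded, $\gamma$ tends to the only rest point in $|\theta|<\theta_L$. ∎

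Now break the symmetry by setting $Y=y+iy_1$ and $Z=z_1+iz$, to first order in $y_1,z_1$. Put
$$J=y\dot y_1-\dot yy_1,\qquad F=\frac{z_1}{z}+\frac{y_1}{y},\qquad n=scF=\frac{c^2\varphi}{\sqrt\kappa}.$$
Zero angular momentum means $z\dot z_1-\dot zz_1=\kappa J$. Also $Y\times\ddot Y=\frac m2(Y\times Z)(r_{23}^{-3}-r_{13}^{-3})$. Hence
$$\dot F=\Big(\frac1{y^2}+\frac\kappa{z^2}\Big)J=\frac{J}{r^2s^2c^2},\qquad \dot J=\frac{3(m+2)s^2c^2}{rD^5}F.\tag{S4}$$
Equivalently,
$$n_{\tau\tau}+\frac v2n_\tau=(K-4w^2)n,\qquad K=\frac{3(m+2)}{D^5}+\cos2\theta\Big(\frac1{4c^3}-\frac2{D^3}\Big).\tag{S5}$$
By (S1), $J$ and $g=F+4J\dot y$ are continuous at the collision. Away from collisions and syzygies, (S4) preserves the condition $FJ>0$.

**Lemma 2.** *Let $n\not\equiv0$ be a solution of (S5) along $\gamma$ that is even or odd at $t=0$. Then $J$ has a value $J_c\ne0$ at the collision. After the return to $\theta=\pi/4$, $|n|$ increases and $n$ has the sign of $-J_c$.*

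*Proof. Step 1: $J$ has no zero for $t>0$ up to and including the collision.* For the odd solution, $J(0)=0$ and $F(0)\neq0$. So $FJ>0$ and $|J|$ increases.

For the even solution, take $n(0)=1$ and put $I=r^2\dot\theta=\sqrt r\,w$. On $\theta\le\pi/4$, $I$ decreases and
$$(In_\theta)_\theta=-I(4-K/w^2)n .$$
There $K\le3(m+2)/D\le\frac{36}{17}u$ and $w^2\ge(1-V^2)u\ge0.837u$. So $\Lambda=-n_\theta/n$ satisfies $\Lambda_\theta\ge1.44+\Lambda^2$, and $J<0$ while $n>0$. If $n$ vanishes on this range, then $FJ>0$ afterwards and we are done.

Otherwise $\Lambda\ge1.2\tan(0.3\pi)>1.65$ at $\theta=\pi/4$. With $F_0=F(\pi/4)>0$, at that point
$$J=-I\Lambda F_0/4\le-0.375\sqrt{u_L}\,F_0 .$$
For $\theta\ge\pi/4$ we have $3(m+2)/D^5\le\frac32u_L$, because $(m+2)^3m^5\le(m+\frac12)^3(m+1)^5$. Also $d\ln r\le2V\,dV/(1-V^2)$, so $r\le1/(1-V^2)$. While $J<0$ we have $F\le F_0$. So $J$ can increase by at most
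$$\tfrac32\sqrt{u_L}\,F_0\int_{\pi/4}^{\pi/2}\frac{s^2c^2\,d\theta}{1-V^2}\le\tfrac32\sqrt{u_L}\,F_0\Big(1.6\cdot\frac\pi{32}+\frac{3.1}{81}\Big)<0.3\sqrt{u_L}\,F_0 .$$
Here Lemma 1 gave $1/(1-V^2)\le1.6$ for $c\ge\frac13$, and $1/(1-V^2)\le3.1$ throughout. Thus $J$ stays negative.

*Step 2: measure time away from the collision, along either the outgoing or the reversed incoming branch. If $J=1$ and $g\le0$ at the collision, then $F<0$ and $J<0$ when $\theta$ reaches $\pi/4$.*

On both branches $\dot y>0$, by concavity of $y$. Define
$$H=4\dot y+\int_0^t\Big(\frac{4my}{r_{13}^3}-\frac\kappa{z^2}\Big)dt=4\dot y+\int\Big(\frac{4mc}{D^3}-\frac1{s^2}\Big)\frac{|d\theta|}{|r^2\dot\theta|}.$$
The bracket is at least $8.7c-s^{-2}$. This function changes sign once on $[\pi/4,\pi/2]$, and it is positive for $c\ge\frac13$. Its integral over $c\le\frac13$ is $8.7(1-\sqrt8/3)-1/\sqrt8>0$. By (S2), the weight $1/|r^2\dot\theta|$ increases with $c$ on $c\le\frac13$. Therefore $H\ge4\dot y$ for $\frac13\le c\le1/\sqrt2$.

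Since $\dot H=-y^{-2}-\kappa z^{-2}<0$, $H$ is also positive for $c\le\frac13$. Moreover,
$$\frac d{dt}(-F-H)=(1-J)(y^{-2}+\kappa z^{-2}),\qquad -F-H\to-g\ge0\quad(t\to0).$$
So $-F\ge H>0$ and $J$ decreases, all the way to $\theta=\pi/4$.

For $\frac13\le c\le1/\sqrt2$ we have $dy\ge0.92\,r\,dc/(1+c)$. On the outgoing branch this holds because $r$ increases. On the other branch it follows from Lemma 1, which gives $|v/w|\le1.1\,s/(1+c)$. Also $D^5<2.51$ on this range. By (S4), $J$ drops by at least
$$12(m+2)\int\frac{s^2c^2}{rD^5}\,dy\ge\frac{72\times0.92}{2.51}\int_{1/3}^{1/\sqrt2}c^2(1-c)\,dc>1.2 .$$

*Step 3.* Time reversal changes $(F,J,g)$ into $(F,-J,g)$. If $g/J_c\ge0$ at the collision, Step 2 on the incoming branch contradicts Step 1. So $g/J_c<0$. By Step 2 on the outgoing branch, $n$ and $n_\tau$ have the sign of $-J_c$ at $\theta=\pi/4$.

From then on, Lemma 1 and (S3) give $4w^2\le4(\frac{10}9-0.85)u_L<1.05u_L$. For $|\theta|\le\pi/4$,
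$$K\ge D^{-3}\big(3(m+2)D^{-2}-2\big)\ge(2.4m+0.32)/D\ge1.1u_L .$$
For $\pi/4\le|\theta|\le\theta_L$, we have $K\ge3(m+2)/D_L^5\ge\frac98u_L$. Thus $K>4w^2$, and (S5) preserves $nn_\tau>0$. ∎

**The collinear solutions.** Fix $E=-1$. Near the Euler rest point use $x=\ln r$ as time, and put $X=(\varphi,\varphi_x)$ and $\Psi=(\psi,\psi_x)$. By the two symmetries,
$$X_x=(B+B_1)X,\qquad\Psi_x=(C+C_1)\Psi,\qquad B_1,C_1=O(r+|X|^2+|\Psi|^2).\tag{S6}$$
By (S2) and (S5), the constant parts are
$$\varphi_{xx}+\tfrac12\varphi_x=\frac{12m+17}{8m+2}\varphi,\qquad\psi_{xx}+\tfrac12\psi_x=-\frac7{8m+2}\psi .$$
So $B$ has eigenvalues $\beta>1$ and $-\beta-\frac12$. Because $m<55/4$, $C$ has eigenvalues $-\frac14\pm i\Omega$ with $\Omega>0$.

Let $X_+=(-1,-\beta)$. Variation of constants gives, for each $\lambda$, a unique collinear solution $\Gamma_\lambda$ ejected from triple collision at $t=0$ with $r^{-\beta}X\to\lambda X_+$. It depends analytically on $\lambda$. Changing the sign of $\lambda$ exchanges bodies 1 and 2, so take $\lambda>0$.

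Put $\rho=r_{13}$, $R=r_{23}$, $\Delta=R+\rho$, $\mu=m+1$, $M=m+2$ and $Q=R+\rho/\mu$. Then
$$\ddot\rho=-\frac\mu{\rho^2}+f,\qquad f=\frac1{R^2}-\frac1{\Delta^2},\qquad \ddot Q=-\frac M\mu\Big(\frac m{R^2}+\frac1{\Delta^2}\Big)\le-\frac M{Q^2},\tag{S7}$$
$$E=\frac{m\dot\rho^2}{2\mu}+\frac{\mu\dot Q^2}{2M}-\frac m\rho-\frac mR-\frac1\Delta .$$
Let $t_*\le\infty$ be the first zero of $\dot Q$. Let $t_1<t_2<\cdots$ be the alternating collisions and maxima of $\rho$, starting with the first collision.

**Lemma 3.** *(i) For each $N\ge1$ there is an interval $[\lambda^-,\lambda^+]\subset(0,\infty)$ on which $t_N$ is continuous, with $\dot Q(t_N)<0$ at $\lambda^-$ and $\dot Q(t_N)>0$ at $\lambda^+$.*

*(ii) If $t_1=t_*$ at $\lambda=\lambda_1$, then $Q(t_1)$ and $\dot Q(t_1)$ have positive $\lambda$-derivatives at $\lambda_1$.*

*Proof.* (i) We allow any $E\le0$. Since $\ddot R-\ddot\rho=M(\rho^{-2}-R^{-2})$, the difference $R-\rho$ is positive, increasing and convex until $t_1$. While $\rho\le R$ we have $\ddot\rho\le-m/\rho^2$.

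If $\rho$ increased forever, the kinetic energy would stay bounded away from zero. Then $\rho$ would be bounded, contradicting the bound on $\ddot\rho$. So $\rho$ has a first maximum $\rho_0$ at a time $t_0<t_*$, and $\rho_0<\mu Q(t_0)/M$.

Regard $f$ as a function of $(\rho,Q)$; it decreases in $Q$. The quantity
$$\frac{\dot\rho^2}2-\frac\mu\rho+\frac\mu{\rho_0}+\int_\rho^{\rho_0}f(\rho',Q)\,d\rho'$$
vanishes at $t_0$ and decreases while $\rho<\rho_0$ and $\dot Q>0$. Hence on $[t_0,t_*]$,
$$\rho\le\rho_0<\frac\mu MQ(t_0),\qquad \rho<R,\qquad\dot\rho^2\le2\mu\Big(\frac1\rho-\frac1{\rho_0}\Big).\tag{S8}$$
So $\rho$ keeps oscillating until $t_*$. If $t_*<\infty$, then $E\le-m/\rho_0$.

As $\lambda\to\infty$, the rescaled $\Gamma_\lambda$ tends to a zero-energy solution, which must have $t_*=\infty$. Thus $t_N<t_*$ for large $\lambda$. As $\lambda\to0$, it tends to the homothetic solution, so $t_*$ comes before any collision.

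The sets of $\lambda$ where $t_N$ comes strictly before, or strictly after, $t_*$ are open, and $t_N=t_*$ on their complement. Let $\lambda'$ be the infimum of the first set, and $\lambda''$ the supremum of the part of the second below $\lambda'$. Then $t_N=t_*$ on $[\lambda'',\lambda']$. A slight enlargement of this interval proves (i).

(ii) Differentiate (S7) in $\lambda$ at fixed $t$. The vector $(\partial_\lambda Q,-\partial_\lambda\rho)$ solves a second-order linear system whose matrix has positive entries. Near $t=0$ both components and their time derivatives are positive, because $\partial_\lambda\varphi\sim-r^\beta$ and $\partial_\lambda r/r=O(r^{2\beta})$. They therefore stay positive until $t_1$.

Since $\rho\sim\text{const}\,(t_1-t)^{2/3}$, this forces $dt_1/d\lambda\le0$. At $\lambda_1$ the two derivatives in question are $\partial_\lambda Q>0$ and $\partial_\lambda\dot Q+\ddot Q\,dt_1/d\lambda>0$. ∎

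For motions near $\Gamma_\lambda$, put $\mathbf q=\mathbf r_1-\mathbf r_3$. Let $\mathbf Q$ point from body 2 to the centre of mass of the pair, and let $\vartheta$ be the angle from $\mathbf Q$ to $\mathbf q$. With $G=\mathbf q\times\dot{\mathbf q}/\mu$,
$$\dot\vartheta=\Big(\frac\mu{\rho^2}+\frac{mM}{\mu Q^2}\Big)G,\qquad\dot G=-\omega\vartheta,\qquad\omega=\frac{\rho Q}\mu(R^{-3}-\Delta^{-3}).\tag{S9}$$
The first equation is exact and the second is linearized. By (S1), $G$ and $h=\vartheta+G\dot\rho$ are regular. At $t_N$, $h$ is a nonzero multiple of $p_2$ for odd $N$, and of $\eta$ for even $N$.

**Lemma 4.** *If $t_N=t_*$, a nonzero solution of (S9) with $h(t_*)=0$ has $G\neq0$ on $[t_1,t_*]$.*

*Proof.* The ratio $P=-h/G$ satisfies $P(t_*)=0$ and
$$0\le-\dot P=\frac{mM}{\mu Q^2}+f+\omega(P+\dot\rho)^2\le\alpha+2\omega P^2,\qquad\alpha=\frac{mM}{\mu Q^2}+f+2\omega\dot\rho^2 .$$
It stays finite on $[t_1,t_*]$ provided $\int\alpha\,dt\int2\omega\,dt<1$.

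By (S8), $R\ge\frac56Q$ and $\Delta\le2R$, so $f\le1.08/Q^2$. Write $R=Q(1-\chi)$ and $\Delta=Q(1+m\chi)$, where $\chi=\rho/(\mu Q)\le1/M$. Then
$$(1-\chi)^{-3}\le1+3\chi+9\chi^2,\qquad(1+m\chi)^{-3}\ge1-3m\chi+2m^2\chi^2 .$$
Hence $\omega\le3\rho^2/(\mu Q^3)$, and (S8) gives $\omega\dot\rho^2\le1.5/Q^2$.

Put $Q_1=Q(t_1)$ and $q=Q_1/Q\in[q_*,1]$. We have shown that
$$\alpha\le\frac{(m+5.1)q^2}{Q_1^2},\qquad\omega\le\frac{3\mu q^3}{M^2Q_1}.$$
By (S7), $\dot Q^2\ge2M(q-q_*)/Q_1$. Therefore
$$\int q^2dt\int q^3dt\le\frac{2Q_1^3}{3M}(1-q_*)(1+2q_*)\le\frac{3Q_1^3}{4M}.$$
So the product is at most $9(m+1)(m+5.1)/(2(m+2)^3)$, which is less than $0.95$ for $m\ge4$. ∎

**The passage near Euler's shape.** For small $\sigma$, define $\gamma_\sigma$ like $\gamma$ but with $v(0)=\sigma$. It too has one collision and tends to the Euler rest point, since that point is attracting among zero-energy isosceles motions. Along $\gamma_\sigma$,
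$$e^{-Cx}\Psi\to\Psi_\sigma\neq0 .$$
The linearized solution with $(\varphi,\varphi_\tau)=\hat X$ at $t=0$ satisfies
$$r^{-\beta}X\to\lambda_\sigma(\hat X)X_+ ,$$
where $\lambda_\sigma$ is linear. These limits are analytic in $\sigma$. By Lemma 2, $\lambda_0\ne0$ on both the even and the odd solution.

Let $\Phi_\lambda$ be the fundamental matrix of the $\Psi$-equation linearized along $\Gamma_\lambda$, normalized by $e^{-Cx}\Phi_\lambda\to\mathrm{Id}$ as $x\to-\infty$. Choose coordinates for $\Psi$ in which $e^{Cx}=e^{-x/4}\mathcal R(\Omega x)$, with $\mathcal R$ a rotation.

**Lemma 5.** *Consider the solution with $E=-1$ and*
$$r=\varepsilon,\quad v=\sigma,\quad\psi=0,\quad\psi_\tau>0,\quad(\varphi,\varphi_\tau)=\varepsilon^\beta\hat X$$
*at $t=0$, and put $\lambda=\lambda_\sigma(\hat X)$. As $\varepsilon\to0$, it first follows the rescaled $\gamma_\sigma$, then stays near Euler's shape, and then converges to $\Gamma_\lambda$. On the last stage,*
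$$\varepsilon^{-1/4}\Psi=\Phi_\lambda\,\mathcal R(\Omega|\ln\varepsilon|)\Psi_\sigma+o(1),$$
*continued through the collisions in the variables $(\eta,p_2)$. The convergence is locally uniform in $(\sigma,\hat X)$.*

*Proof.* Fix a large $x_0$. Up to $x=x_0+\ln\varepsilon$, rescale lengths by $1/\varepsilon$. By smooth dependence and symmetry, $\Psi$ converges to its value on $\gamma_\sigma$, and $\varepsilon^{-\beta}X$ converges to the linearized solution.

Next follow (S6) up to a small fixed radius $r_1$. While $\int(r+|X|^2+|\Psi|^2)\,dx\le1$, Gronwall's inequality gives
$$X=O(r^\beta),\qquad\Psi=O((\varepsilon/r)^{1/4}).$$
For large $x_0$ and small $r_1$, these bounds keep the integral below $1/2$. So they hold up to $r_1$.

On the middle range $x_0+\ln\varepsilon+A\le x\le-A$, they give $\int(|B_1|+|C_1|)\,dx=O(e^{-A/2})$, uniformly in $\varepsilon$. Hence at $x=-A$,
$$r^{-\beta}X=\lambda X_++o(1),\qquad\varepsilon^{-1/4}e^{-Cx}\Psi=\mathcal R(\Omega|\ln\varepsilon|)\Psi_\sigma+o(1),$$
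where the errors vanish when first $\varepsilon\to0$ and then $A\to\infty$. For $x\ge-A$, Gronwall's inequality in these scaled variables has integrable coefficients, uniformly in $A$. This proves the assertion up to $r_1$. The rest takes finite regularized time, and the transverse equations are odd in the transverse variables. ∎

**Proof of Theorem 1.** In Lemma 5 take $\sigma=0$ and $\varphi=0$. Then $Z=\dot Y=0$, which is (1) up to rotation and scale. By Lemma 2 we may use $(\lambda,\varepsilon)$ as parameters.

Fix $N\ge1$ and let $\lambda\in[\lambda^-,\lambda^+]$. For the actual solution, define $t_N$ as the corresponding zero of $\xi$ if $N$ is odd, or of $p_1$ if $N$ is even. These zeros are transversal. At $t_N$ put
$$F_1=\dot Q,\qquad F_2=p_2\ \ (N\text{ odd}),\qquad F_2=\eta\ \ (N\text{ even}).$$
By Lemma 5, $F_1$ tends to its value on $\Gamma_\lambda$, and
$$\varepsilon^{-1/4}F_2=A(\lambda)\cos\chi+o(1),\qquad\chi=\Omega|\ln\varepsilon|+\chi_0(\lambda),$$
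with $A>0$ and $\chi_0$ continuous.

Let $\nu$ be a large integer and consider the rectangle $(\lambda,\chi)\in[\lambda^-,\lambda^+]\times[\nu\pi,(\nu+1)\pi]$. The function $F_1$ has opposite signs on one pair of opposite sides, and $F_2$ on the other pair. The Poincaré–Miranda theorem gives a common zero.

*Periodicity.* At this zero, the bodies are collinear at $t_N$ and all velocities are perpendicular to their line. If $\mathcal M$ is the reflection in that line, then $\mathbf r_i(t_N+t)=\mathcal M\mathbf r_i(t_N-t)$. Conditions (1) give $\mathbf r_1(-t)=-\mathbf r_2(t)$ and $\mathbf r_3(-t)=-\mathbf r_3(t)$. So a shift by $2t_N$ applies $-\mathcal M$ and exchanges bodies 1 and 2. Hence $4t_N$ is a period.

*Absence of collisions.* For large $\nu$, the pair 1–2 misses its collision, because $J_c\neq0$. As $\nu\to\infty$, every limit value of $\lambda$ has $t_N=t_*$. The corresponding limit of $\varepsilon^{-1/4}(G,h)$ is nonzero and has $h(t_*)=0$. By Lemma 4, $G\neq0$ from $t_1$ to $t_N$ for large $\nu$. So the pair 1–3 misses all its collisions too.

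*The word.* Since $\lambda>0$, Lemma 2 gives $J_c>0$. So $Y\cdot Z>0$ just before the close approach of 1 and 2, and this approach produces the syzygies $2,1$ in that order. Next come $k$ syzygies of type 3, where $k\to\infty$ as $\nu\to\infty$. After that $\vartheta$ is monotone by (S9), so types 1 and 3 alternate. The half period therefore reads
$$3\;\;21\;\;3^k\;\;(13)^{N-1}1\;\;3^k\;\;12 .$$
The other half is the same with 1 and 2 exchanged. The full sequence is not a repetition, so $4t_N$ is the least period.

Just before the first close approach of 1 and 3, the orientation of the triangle is given by the sign of $G$. This sign alternates with $\nu$, because $\chi=(\nu+\frac12)\pi+o(1)$. Hence $k$ takes both parities infinitely often.

Successive syzygies cross the equator in opposite directions. So, after a reflection if necessary, the half period gives
$$b\,a^{-1}a^{(-1)^kN}a^{-1}\,b=ba^jb,\qquad j=(-1)^kN-2 .$$
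The full word is $ba^jb\,ab^ja$, a cyclic shift of $ab^jaba^jb$. Every $j\neq-2$ occurs. Different $k$ give different orbits. The length $2|j|+4$ and the absolute exponent sum $|j+2|$ of each letter together determine $j$. ∎

**Proof of Theorem 2.** Take $N=1$ and a value $\lambda_1$ with $t_1=t_*$. On the section $\xi=0$, $p_1<0$ use the coordinates $(Q,\dot Q,\eta,p_2)$. Choose $\varepsilon_*$ so that the limiting $p_2$ vanishes for $\sigma=0$, $\lambda=\lambda_1$, with $k$ odd. Put $\varepsilon_\nu=\varepsilon_*e^{-2\pi\nu/\Omega}$. Fix any sequence of $l$ labels from $\{1,2\}$. The $i$th label names the body that will pair with body 3 in the $i$th excursion.

For $0\le i<l$, take a solution as in Lemma 5, or its mirror image, with parameters $\sigma_i$, $\varepsilon=\varepsilon_\nu e^{x_i}$ and $\hat X_i$. For $i=0$ impose $\sigma_0=0$ and $\varphi=0$. Follow the $i$th solution forward to the section of excursion $i+1$. For $i\ge1$, follow it also backward to the section of excursion $i$.

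By Lemma 2, the forward and backward coefficients $\lambda_i^\pm$ are coordinates for $\hat X_i$ when $i\ge1$. For $i=0$ only $\lambda_0^+$ is needed. Our base point is
$$\sigma_i=x_i=0,\qquad|\lambda_i^\pm|=\lambda_1,$$
with the signs prescribed by the labels. At this point each $\hat X_i$ is even or odd.

We require consecutive solutions to agree on the first $l-1$ sections, and $\dot Q=p_2=0$ on the last. These are $4l-2$ equations in $4l-2$ unknowns. Divide the $(\eta,p_2)$ equations by $\varepsilon_\nu^{1/4}$. By Lemma 5, the system converges uniformly near the base point to an analytic system as $\nu\to\infty$.

In the limit, a forward solution gives $(Q,\dot Q)$ as a function of $|\lambda^+|$ alone, and $(\eta,p_2)=\pm\Pi(\sigma,x,|\lambda^+|)$ for an analytic map $\Pi$. A backward solution gives the same expressions with $\lambda^-$ in place of $\lambda^+$, and with $\sigma$, $\dot Q$ and $p_2$ reversed. Choose the mirror images successively so that the signs agree. Then the base point is a zero of the limit system.

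The Jacobian there is block triangular. The block for the $\lambda$'s is invertible by Lemma 3(ii). The map $\Pi(\cdot,\cdot,\lambda_1)$ is a local diffeomorphism of the plane. Indeed, the $\gamma_\sigma$ cross $\theta=0$ transversally, and $\lim e^{-Cx}\Psi$ is a regular coordinate on solutions tending to the focus. So the remaining matching equations read
$$(\sigma_i,x_i)=\mathcal T(\sigma_{i-1},x_{i-1}),$$
for a local diffeomorphism $\mathcal T$ that fixes the origin and does not depend on the labels.

Let $\mathbf e=(0,1)$, and let $\mathcal L$ be the differential at the origin of the second component of $\Pi(\cdot,\cdot,\lambda_1)$. The Jacobian is invertible exactly when $\mathcal L(D\mathcal T^{\,l-1}\mathbf e)\neq0$. This holds for $l=1$, because the cosine above has simple zeros. If it failed for both $l$ and $l+1$, then $\mathbf e$ would be an eigenvector of $D\mathcal T$, and it would fail for $l=1$ too. So it holds for at least one of any two consecutive values of $l$.

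For such $l$, degree theory gives exact zeros for all large $\nu$, tending to the base point. They are periodic orbits, as before. All approaches of 1 and 2 are collisionless by Lemma 2. The other close approaches are collisionless because the limiting $\eta$ is nonzero.

A period contains $4l-2$ excursions. Each gives its label, with an odd block of 3's on each side. Each passage between excursions gives a pair $12$ or $21$, one 3, and another such pair. Replacing each odd block by a single 3 leaves a reduced syzygy sequence. Thus the word has length $20l-10$, and the single letters between consecutive 3's recover the cyclic sequence of labels.

Each class of words therefore comes from at most $16l$ label sequences. If some least periods are shorter, distinct words of equal length still have distinct roots. So there are at least $2^l/(16l)$ families with $L_f\le20l-10$, which proves the theorem. ∎

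**Proof of Theorem 3.** At $E=-1$, the periods in Theorem 1 accumulate, as $\nu\to\infty$, only at values $4t_*$ of solutions $\Gamma_\lambda$ with $t_N=t_*$. We estimate $t_*$ uniformly over these solutions.

The energy at $t_*$ and at $t_0$ gives $m\le\rho_0\le2m+1$. By (S7) and (S8), on $[t_1,t_*]$ we have
$$Q\ge m,\qquad\dot Q^2=O(1/Q),\qquad Q^3\ge Mt^2/2 .$$
The last bound follows by integrating $\ddot Q(t')\le-M/Q(t)^2$ twice over $t'\le t$. So the energy of the pair is
$$\frac{m\dot\rho^2}{2\mu}-\frac m\rho=-1+O(1/Q).$$

Since $-\mu/\rho^2\le\ddot\rho\le-m/\rho^2$, the time $t_1$ is uniformly bounded. The intervals between collisions are uniformly bounded above and below. For large $t$, the maxima of $\rho$ are $m+o(1)$ and $\ddot\rho=-(\mu+o(1))/\rho^2$. So these intervals tend to the Kepler period $2\pi(m/2)^{3/2}\mu^{-1/2}=T_K$.

There are $\lceil N/2\rceil$ collisions up to $t_*$. Hence $4t_*=2N(T_K+o(1))$, while $L_f=2N+O(1)$. Choosing $\nu$ large enough for each $j$ proves the theorem. ∎
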